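# Solving Laplacian Systems in Linear Work and Polylogarithmic Depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve a linear system in the Laplacian of a weighted graph with $m$ edges, to accuracy $\varepsilon$, in $O(m\log(1/\varepsilon))$ expected time including all preprocessing. The algorithm has polylogarithmic depth. The best previous sequential bound was $O(m(\log\log n)^{O(1)}\log(1/\varepsilon))$, and previous solvers of polylogarithmic depth lost several logarithmic factors in work on sparse graphs. The main tool is a linear-work construction of leverage-score bounds that hold simultaneously along a whole chain of preconditioners.

## 1. Introduction

Baumann and Zöcklein [BZ26] showed that subsampling and low-diameter decompositions give a fast parallel way to bound leverage scores. Their motivating application is solving Laplacian systems. We show that this problem can be solved in linear work.

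Throughout, the input is a connected graph $G$ with $n$ vertices, $m$ edges and Laplacian $L$. Its weights lie in $[1,W]$, where $\log W\le\log^{O(1)}n$. We write $\|x\|_A^2=x^\top Ax$.

**Theorem 1.** Given $b\perp\mathbf 1$ and $\varepsilon\in(0,1/2]$, a randomized algorithm returns $x$ with
$$\mathbb E\|x-L^+b\|_L^2\le\varepsilon^2\|L^+b\|_L^2 .$$
Its expected work is $O(m\log(1/\varepsilon))$ and its expected depth is $\log^{O(1)}n\cdot\log(1/\varepsilon)$. Both bounds include all preprocessing.

The error guarantee has the same form as in the best previous solver [JS21], which is stated for polynomially bounded weights. We count arithmetic operations at unit cost. Our constants, and the exponent in the depth, are large, and we make no claim of practicality.

### Previous results

The table omits the factor $\log(1/\varepsilon)$.

| Source | Work | Depth |
|---|---|---|
| Spielman–Teng [ST04] | $m\log^{O(1)}n$ | sequential |
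| Koutis–Miller–Peng [KMP11] | $m\log n\,(\log\log n)^{O(1)}$ | sequential |
| Cohen et al. [CKM+14] | $m\sqrt{\log n}\,(\log\log n)^{O(1)}$ | sequential |
| Jambulapati–Sidford [JS21] | $m(\log\log n)^{6+2\sqrt{10}+\chi}$, any $\chi>0$ | sequential |
| Peng–Spielman [PS14] | $m\log^{O(1)}n$ | $\log^{O(1)}n$ |
| Sachdeva–Zhao [SZ23] | $m\log^3n\log\log n$, or $(m+n\log^5n)\log n\log\log n$ | $\log^2n\log\log n$ |
| **Theorem 1** | $m$ | $\log^{O(1)}n$ |

Linear time was known for planar graphs [KM07] and for graphs with $m\ge n\log^Cn$, where $C$ is a large constant [KLP12]. It was also known after superlinear preprocessing [LPS15].

### The structural result

Let $\ell_e=1/w_e$ be the *length* of an edge, and let $R$ denote effective resistance.

**Theorem 2.** Let $1\le\bar\eta\le\log^{O(1)}n$. In $O(m)$ expected work and polylogarithmic expected depth one can compute

- a spanning tree $T$,
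- numbers $\lambda_e\in[0,\ell_e]$ that vanish exactly on $T$, and
- positive integers $a_e$ for $e\notin T$, with $\sum a_e=O(m)$,

with the following property. Let $G_\eta$ be $G$ with lengths $\ell_e/\eta+\lambda_e$. Then
$$\frac{R_{G_\eta}(e)}{\ell_e/\eta+\lambda_e}\le a_e\,\eta^{-3/4}\qquad\text{for all }e\notin T\text{ and all }\eta\in[1,\bar\eta].$$

The left side is the leverage score of $e$ in $G_\eta$. The inequality holds with certainty.

We also obtain a consequence for sparsification.

**Corollary 3.** With high probability, all effective resistances of edges can be approximated within a constant factor in $O(m\log n)$ expected work and polylogarithmic expected depth. The same bounds, independent of $\varepsilon$, suffice to compute a $(1\pm\varepsilon)$ spectral sparsifier with $O(n\varepsilon^{-2}\log n)$ edges.

The algorithm of [BZ26] produces $O(n\varepsilon^{-2}\log^3n)$ edges in $O(m\log n\log(nW))$ work. It is solver-free and has smaller depth than ours.

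### Approach and credit

Two obstacles stand between existing methods and linear time.

The first is certifying small resistances with constant work per edge. Short paths lose a factor $\log n$, and random projections need $\log n$ repetitions. Section 3 gives a linear-work partition into sets of constant resistance diameter. Such partitions were introduced in [AALO18]; see also [PSZZ26]. Ours also satisfies an interpolation inequality, which lets us compose resistance bounds across rounds without rescanning the input in each round (Sections 4 and 5).

The second is that an inexact solve in a sampled preconditioner is accurate only in the sampled norm, which can differ from the true norm by an unbounded factor. In Section 6 we therefore recurse on the unsampled graphs $G_\eta$ and sample the matrix–vector products instead.

We use several known ideas:

- Scaling up one tree along a chain comes from [KMP11], analysis in expectation from [CKM+14], and ultrasparse subgraphs of low resistance stretch from [JS21].
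- Our clustering is that of [MPX13], with capped shifts as in [FGV21].
- Our forest follows [AKPW95], and moving edges to its roots follows [Mad10].
- Truncated walks come from [ST04], and their analysis adapts the entropy method of [BDKY15].
- Lemma 5 is a simple additive sparsifier in the sense of [BST19].
- The interpolation step is modeled on [Hed72].

## 2. Preliminaries

Intermediate graphs may have parallel edges. Loops are never cut and are ignored. For $f:V\to\mathbb R$ and $e=xy$, put
$$\nabla_ef=|f(x)-f(y)|,\qquad \mathcal E_G(f)=\sum_e(\nabla_ef)^2/\ell_e .$$
Then $R_G(x,y)=\max\{(f(x)-f(y))^2:\mathcal E_G(f)\le1\}$. Resistance is a metric, and it does not increase when edges are added or shortened.

For a partition $\mathcal P$, $\operatorname{cut}_G(\mathcal P)$ is the number of edges joining different parts. For $\gamma\in(0,1]$, the symbol $C_\gamma$ denotes a quantity of the form $\exp(O(\gamma^{-5}))$.

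For a tree $T$ and a vertex set $U$, the *compressed tree* $T|U$ is obtained from the smallest subtree containing $U$ by suppressing the degree-two vertices outside $U$ and adding up lengths. It has at most $2|U|$ vertices.

**Model.** We use a randomized CRCW PRAM with unit-cost real arithmetic. Logarithms and rounding are used only to set parameters, bucket lengths and draw random variables. "Polylog" always refers to the $n$ of the input graph.

The following standard primitives take linear expected work and polylog expected depth:

- prefix sums, Euler tours, and sums over subtrees and root paths [JáJ92];
- grouping by key [GSSB15];
- connected components and minimum spanning forests [CKT96];
- batches of lowest-common-ancestor queries [SV88].

They also give tree distances, tree compression, exact solves in tree Laplacians, and stable sorting on polylog many keys. At constant accuracy, our algorithm is a sequence of polylog many parallel steps of this kind. Additive polylog overheads in work are therefore absorbed by $O(m)$, and we omit them.

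**Lemma 4 (capped shifts).** Let $\beta,p\in(0,1)$ and $r=\lceil\beta^{-1}\ln(1/p)\rceil$. In linear expected work and $r\cdot$polylog depth, one can partition an unweighted multigraph into clusters with the following properties.

1. Each cluster is spanned by a tree of depth at most $r$, rooted at its *center*.
2. Each vertex is *marked* with probability at most $p$, except that one chosen vertex may be forced to be marked. A cluster is marked if its center is.
3. For each edge, the probability that it joins two different clusters that are not both marked is at most $4\beta$.

*Proof.* Draw independent integers $\sigma_v\ge0$ with $\Pr[\sigma_v\ge t]=(1-\beta)^t$, and give the forced vertex $\sigma_v=r$. Mark $v$ if $\sigma_v\ge r$. Vertex $x$ joins the $v$ that maximizes $\min(\sigma_v,r)-\operatorname{dist}(v,x)$, with ties broken by a fixed order.

If $x$ joins $v$, then $\operatorname{dist}(v,x)\le r$, and every vertex on a shortest $v$–$x$ path also joins $v$. The clusters are found by a breadth-first search of $r+1$ rounds, in which $v$ starts at time $r-\min(\sigma_v,r)$.

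Fix an edge $xy$, an unforced vertex $v$, and all shifts other than $\sigma_v$. If $v$ can win $x$ at all, it does so exactly when $\sigma_v\ge t$, for some threshold $t$. If $v$ is unmarked and $\sigma_v\ge t+2$, it also wins $y$. By memorylessness,
$$\Pr[v\text{ is unmarked and wins }x\text{ but not }y]\le2\beta\Pr[v\text{ wins }x].$$
Sum over $v$, and then exchange $x$ and $y$. ∎

**Lemma 5 (uniform sampling).** Let $X$ be a multigraph with $N$ vertices and maximum degree at most $d$, and let $\Delta\le d$ be a positive integer. In linear work one can sample a subgraph $S$ of maximum degree at most $\Delta$ such that, simultaneously for all partitions $\mathcal P$,
$$\operatorname{cut}_X(\mathcal P)\le\frac d\Delta\big(\operatorname{cut}_S(\mathcal P)+Z\big),\qquad\text{where }\mathbb EZ\le3N\sqrt\Delta .$$

*Proof.* Keep each edge independently with probability $\Delta/d$, obtaining $S_0$. Form $S$ by deleting at each vertex the edges in excess of $\Delta$. Each degree in $S_0$ has mean and variance at most $\Delta$, so at most $N\sqrt\Delta$ edges are deleted in expectation.

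For a two-coloring $c$ of the vertices, let $Y_c=(\Delta/d)\operatorname{cut}_X(c)-\operatorname{cut}_{S_0}(c)$. A Bernoulli variable $\xi$ of mean $p$ satisfies $\mathbb Ee^{t(p-\xi)}\le e^{pt^2/2}$ for $t\ge0$. Hence $\mathbb Ee^{tY_c}\le e^{t^2N\Delta/4}$. Taking $t=2/\sqrt\Delta$ gives
$$\mathbb E\max_cY_c\le(N\ln2+t^2N\Delta/4)/t\le N\sqrt\Delta .$$
If the parts of a partition are two-colored at random, each cut edge stays cut with probability $1/2$. So the corresponding deviation for any partition is at most $2\max_cY_c$. ∎

Consider a list of *items*, each located at a vertex of a rooted forest $F$, sorted by preorder. Split the list into consecutive *blocks*. The *leader* of a block is its first item. The *radius* of a block is the largest $F$-distance from the leader to an item. For a function $f$, the *oscillation* $\operatorname{osc}$ of a block is the largest value of $|f(\text{item})-f(\text{leader})|$.

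**Lemma 6 (blocks).**

(a) Summing over the blocks of radius at most $D$, we have $\sum\operatorname{osc}^2\le2D\,\mathcal E_F(f)$.

(b) If all items lie in $k$ vertex-disjoint subtrees of diameter at most $D$, then at most $2k$ blocks have radius greater than $D$.

*Proof.* (a) Assign to a block the segment of the Euler tour between the first visits to its first and last items. Different segments share no step, so each edge lies in at most two of them. The path from the leader to any item uses only edges of the segment. Apply Cauchy–Schwarz along that path.

(b) The descendants of the top vertex of each subtree form a preorder interval. An item belongs to the subtree whose interval is the smallest one containing it. So the subtree can change along the list only at one of the $2k$ interval endpoints. ∎

## 3. A resistance partition in linear work

All lengths in this section equal one.

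**Proposition 7.** There is an absolute constant $\Delta\ge10^4$ with the following property. Let $S$ have $N$ vertices and maximum degree at most $\Delta$. In $O(N)$ expected work and polylog depth one can compute a partition $\mathcal P$ and a nonnegative matrix $\Phi\in\mathbb R^{V(S)\times E(S)}$ with row sums at most one. The matrix is stored implicitly and can be applied within the same bounds. Moreover:

1. $\mathbb E\operatorname{cut}_S(\mathcal P)\le\Delta N/8$.
2. Suppose that $a,b$ lie in the same part and that $(\nabla_ef)^2\le z_e$ for all $e$. Then for every $\gamma\in(0,1]$,
$$(f(a)-f(b))^2\le C_\gamma\big((\Phi z)_a+(\Phi z)_b\big)^{1-\gamma}\,\mathcal E_S(f)^\gamma. \tag{1}$$

For $\gamma=1$, this says that every part has constant diameter in the metric $R_S$. For small $\gamma$, the inequality is nearly as strong as having a random path of constant length from $a$ to $b$.

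### 3.1 Refining a partition

We first refine a given partition so that, within each part, short random walks either overlap or spread out.

**Lemma 8.** Let $S$ have $N$ vertices and maximum degree at most $\Delta$, where $\Delta$ is now arbitrary. Let $\mathcal Q$ be a partition and let $\delta,\theta\in(0,1/2]$. Put
$$r=\lceil\delta^{-1}\ln(1/(\delta\theta))\rceil,\qquad\tau=\lceil1600\,r^2\delta^{-1}\ln(2/\theta)\rceil .$$
Let $S'$ consist of the edges not cut by $\mathcal Q$, and let $P=I-L_{S'}/(2\Delta)$. One can compute a time $t<\tau$ and a refinement $\mathcal P$ of $\mathcal Q$, with each part labeled *closed* or *open*, such that:

1. $\mathbb E\operatorname{cut}(\mathcal P)\le\operatorname{cut}(\mathcal Q)+6\delta\Delta N$.
2. If $a,b$ lie in the same closed part, some probability vector is entrywise at most both $4P^t(a,\cdot)$ and $4P^t(b,\cdot)$.
3. If $a$ lies in an open part, some probability vector $\omega_a\le4P^t(a,\cdot)$ has all entries at most $4\tau\theta$.

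The expected work is $O(N\Delta\tau\theta^{-1}\log(\Delta/\theta))$ and the depth is $\tau\cdot$polylog.

*Proof.* Define matrices by $h^0=I$ and $h^{t+1}=(Ph^t-\theta)_+$, where the subtraction and the positive part are entrywise. By induction,
$$P^t-t\theta\le h^t\le P^t\quad\text{entrywise}. \tag{2}$$
In particular, all row and column sums of $h^t$ are at most one. Each row $h^t_a$ has at most $1/\theta$ nonzero entries. So $h^0,\dots,h^\tau$ can be computed within the stated bounds.

*Neighboring rows are usually close.* Let $\varphi(u)=\int_0^u\ln(1+s/\theta)\,ds$ and $\Psi(h)=\sum_{a,x}\varphi(h_a(x))$. The function $\varphi$ is nonnegative and increasing, and $\varphi''(u)=1/(u+\theta)$. Therefore
$$\varphi\Big(\frac{u+v}2\Big)\le\frac{\varphi(u)+\varphi(v)}2-\frac{(u-v)^2}{8(u+v+\theta)} .$$
Row $a$ of $Ph$ is the average of $\Delta$ vectors $(h_a+h_b)/2$: one for each edge $ab$ of $S'$, and the rest with $b=a$. By convexity, and since truncation only lowers $\Psi$,
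$$\Psi(h^{t+1})\le\Psi(h^t)-\frac1{4\Delta}\sum_{ab\in S'}X^t_{ab},\qquad X^t_{ab}=\sum_x\frac{(h^t_a(x)-h^t_b(x))^2}{h^t_a(x)+h^t_b(x)+\theta}.$$
Since $\Psi(h^0)\le N\ln(2/\theta)$, some $t<\tau$ has $\sum X^t_{ab}\le4\Delta N\ln(2/\theta)/\tau$. Cauchy–Schwarz on the union of the two supports gives $\|h^t_a-h^t_b\|_1^2\le4X^t_{ab}$.

Call an edge $ab$ of $S'$ *rough* if $\|h^t_a-h^t_b\|_1>1/(10r)$. For this $t$, at most $\delta\Delta N$ edges are rough. The algorithm picks the $t<\tau$ with the fewest rough edges. Write $h=h^t$.

*The partition.* Apply Lemma 4 to the non-rough edges of $S'$, with $\beta=\delta$ and $p=\delta\theta$. A vertex $a$ with center $c$ satisfies $\|h_a-h_c\|_1\le0.1$. Each cluster whose center has $\|h_c\|_1\ge1/2$ becomes a closed part. The remaining vertices of each part of $\mathcal Q$ form one open part.

In a closed part, $\min(h_a,h_b)$ has mass at least $0.3$. Normalizing it proves item 2. In an open part, $P^t(a,\cdot)-h_a$ has mass at least $0.4$. Normalizing it and using (2) proves item 3.

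For item 1, fix a vertex $a$. Any $c$ with $\|h_c\|_1\ge1/2$ and $\|h_a-h_c\|_1\le0.1$ has $h_c$-mass at least $0.4$ on the support of $h_a$. Column sums are at most one, so there are at most $2.5/\theta$ such $c$. Hence $a$ lies in a marked closed part with probability at most $2.5\delta$.

A newly cut edge is rough, or has an endpoint in a marked closed part, or is covered by item 3 of Lemma 4. The expected number of newly cut edges is thus at most $\delta\Delta N+(5\delta+4\delta)\Delta N/2\le6\delta\Delta N$. ∎

### 3.2 Proof of Proposition 7

We use levels $q=q_0,q_0+1,\dots$ with parameters
$$\delta_q=q^{-2},\qquad\Delta_q=q^4,\qquad B_q=2^q,\qquad\theta_q=2^{-q^{3/2}} .$$
Let $\tau_q=q^{O(1)}$ be the value of $\tau$ in Lemma 8 for $\delta_q$ and $\theta_q$. Fix a constant $q_0\ge200$ so large that
$$4\tau_q\theta_qB_q/\delta_q<1\quad\text{for all }q\ge q_0. \tag{3}$$
Put $\Delta=\Delta_{q_0}$ and $S_{q_0}=S$.

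**Coarsening.** Suppose $S_q$ has $N_q$ vertices and maximum degree at most $\Delta_q$. If $N_q\le B_q$, declare its whole vertex set to be one *small* cluster and stop. All later levels are then empty. Otherwise proceed as follows.

1. Apply Lemma 4 with $\beta=\delta_q$ and $p=\delta_q/B_q$. The resulting radius is $r_q=O(q^3)$.
2. Call a cluster *large* if it is marked or has more than $B_q/\delta_q$ vertices, and *small* otherwise.
3. List each large cluster in preorder of its tree. Split the list into blocks of $B_q$ vertices, the last possibly shorter. Let $\pi(x)$ be the block containing $x$.
4. Delete the small clusters and contract the blocks. Apply Lemma 5, with $d=B_q\Delta_q$ and target degree $\Delta_{q+1}$, to obtain $S_{q+1}$.

Since $N_q\le N$, there are $O(\log N)$ levels. Given $S_q$, the expected number of large clusters is at most $2\delta_qN_q/B_q$. Hence $\mathbb EN_{q+1}\le(1+2\delta_q)\mathbb EN_q/B_q$. With $\Pi_q=B_{q_0}\cdots B_{q-1}$, this gives
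$$\Pi_q\,\mathbb EN_q\le2N. \tag{4}$$

**Refinement.** Go back from the last level to $q_0$. Let $\mathcal Q_q$ consist of the small clusters of $S_q$ and the preimages under $\pi$ of the parts of $\mathcal P_{q+1}$. Apply Lemma 8 with parameters $\Delta_q,\delta_q,\theta_q$ to obtain $\mathcal P_q$, a walk matrix $P_q$ and a time $t_q$. Output $\mathcal P=\mathcal P_{q_0}$.

Each $\omega_a$ is supported on the part of $\mathcal Q_q$ containing $a$. By (3), a small cluster has too few vertices to support it. So no vertex of a small cluster lies in an open part.

**Cost.** Level $q$ takes $N_q2^{O(q^{3/2})}$ work and $q^{O(1)}\cdot$polylog depth. By (4), $\mathbb EN_q\le N2^{-q^2/2+O(q)}$. The total expected work is therefore $O(N)$.

**Cut edges.** Let $c_q=\mathbb E\operatorname{cut}_{S_q}(\mathcal P_q)/\Delta_q$. Edges leaving small clusters contribute at most $2\delta_q\mathbb EN_q$ to $c_q$, by Lemma 4. Refinement contributes at most $6\delta_q\mathbb EN_q$. Lemma 5 handles the other edges, since it holds for all partitions at once. Thus
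$$c_q\le8\delta_q\mathbb EN_q+B_q\big(c_{q+1}+3\delta_{q+1}\mathbb EN_{q+1}\big).$$
Multiply by $\Pi_q$, sum over $q$, and use (4). This gives $c_{q_0}\le22N\sum_{q\ge q_0}q^{-2}\le N/8$, which is item 1.

**Splitting $f$ by scale.** Put $f_{q_0}=f$, and let $f_{q+1}$ assign to each block the value of $f_q$ at its leader. Let $o_q(x)=|f_q(x)-f_{q+1}(\pi(x))|$ on large clusters, and $o_q=0$ elsewhere. Define
$$s_q(a)=4\sum_xP_q^{t_q}(a,x)\big(|f_q(a)-f_q(x)|+o_q(x)\big).$$
Define a matrix $K_q$ by $K_q(a,y)=\omega_a(\pi^{-1}(y))$ if $a$ lies in an open part, and $K_q(a,y)=0$ otherwise. Put $g^{(q)}=s_q+K_qg^{(q+1)}$. We claim that
$$|f_q(a)-f_q(b)|\le g^{(q)}(a)+g^{(q)}(b)\quad\text{whenever $a,b$ share a part of }\mathcal P_q. \tag{5}$$

For a closed part, average the triangle inequality through a vertex drawn from the vector in Lemma 8(2). This covers the last level, where all parts are closed.

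For an open part, draw $x\sim\omega_a$ and $y\sim\omega_b$. Then $\pi(x)$ and $\pi(y)$ share a part of $\mathcal P_{q+1}$. Use the triangle inequality along $a,x,\pi(x),\pi(y),y,b$. Apply (5) at level $q+1$ to the middle step, and take expectations. This proves (5).

Unrolling the definition gives
$$g^{(q_0)}=\sum_qg_q,\qquad g_q=K_{q_0}\cdots K_{q-1}s_q .$$
We bound each $g_q$ in two ways.

**First bound, by energy.** Let $\mathcal E_q=\mathcal E_{S_q}(f_q)$. Blocks have radius at most $2r_q$, so Lemma 6(a) gives $\sum\operatorname{osc}^2\le4r_q\mathcal E_q$. Consequently
$$\|o_q\|_2^2\le4B_qr_q\mathcal E_q,\qquad\mathcal E_{q+1}\le(3+12\Delta_{q+1}r_q)\,\mathcal E_q .$$
The eigenvalues of $P_q$ lie in $[0,1]$, so $I-P_q^t\preceq t(I-P_q)$. Therefore
$$\sum_{a,x}P_q^{t_q}(a,x)(f_q(a)-f_q(x))^2=2f_q^\top(I-P_q^{t_q})f_q\le\tau_q\mathcal E_q .$$
With Jensen's inequality, these estimates give $\|s_q\|_2^2\le2^{O(q\log q)}\mathcal E_S(f)$.

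Every $K_i$ has row sums at most one, and the entries of $K_{q-1}$ are at most $4\tau_{q-1}\theta_{q-1}B_{q-1}$. By Jensen's inequality again,
$$\|g_q\|_\infty^2\le\|K_{q-1}s_q\|_\infty^2\le4\tau_{q-1}\theta_{q-1}B_{q-1}\|s_q\|_2^2 .$$
Hence
$$\|g_q\|_\infty\le2^{-q^{3/2}/2+O(q\log q)}\sqrt{\mathcal E_S(f)}. \tag{6}$$
This also holds for $q=q_0$, because $q_0$ is a constant.

**Second bound, by a computable average.** For $u\in\mathbb R^{E(S)}$ define the following quantities. All are linear in $u$, with nonnegative coefficients.

- $u_{q_0}=u$.
- $\bar o_q(x)$ is the $u_q$-length of the tree path from $x$ to its leader. It is zero on small clusters.
- $u_{q+1}(e)=\bar o_q(x)+u_q(e)+\bar o_q(y)$, for each edge $e=xy$ of $S_q$ that survives in $S_{q+1}$.
- $y_q(a)=\sum_{e\ni a}u_q(e)/(2\Delta_q)$.
- $\bar s_q=4\big(\sum_{i<t_q}P_q^iy_q+P_q^{t_q}\bar o_q\big)$.

Let $\bar K_q(a,y)=4P_q^{t_q}(a,\pi^{-1}(y))$, so that $K_q\le\bar K_q$ entrywise. Put $\Phi_qu=\bar K_{q_0}\cdots\bar K_{q-1}\bar s_q$.

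Take $u=\nabla f$. By induction, $\nabla f_q\le u_q$ and $o_q\le\bar o_q$. The vector $\sum_{i<t_q}P_q^iy_q$ bounds the expected $u_q$-length of a $t_q$-step walk from each starting vertex, so $s_q\le\bar s_q$. Hence $g_q\le\Phi_q\nabla f$.

Taking $u=\mathbf 1$ shows that the row sums of $\Phi_q$ are at most
$$\Lambda_q:=4^{q}(\tau_q+2r_q)\prod_{q_0\le i<q}(1+4r_i)=2^{O(q\log q)}.$$
Define $\Phi=\sum_q2^{-q}\Lambda_q^{-1}\Phi_q$. Its row sums are at most one. To apply it, compute all $\bar s_q$ in one pass through the levels, and combine them by Horner's rule on the way back. This costs $N_qq^{O(1)}$ at level $q$.

If $(\nabla f)^2\le z$, then Jensen's inequality gives
$$g_q(a)\le2^q\Lambda_q(\Phi\nabla f)_a\le2^{O(q\log q)}\sqrt{(\Phi z)_a}. \tag{7}$$

**Interpolation.** Multiply the $\gamma$-th power of (6) by the $(1-\gamma)$-th power of (7), and sum over $q$. For an absolute constant $C$,
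$$g^{(q_0)}(a)\le(\Phi z)_a^{(1-\gamma)/2}\,\mathcal E_S(f)^{\gamma/2}\sum_q2^{Cq^{5/4}-\gamma q^{3/2}/2}.$$
The terms with $q\ge(4C/\gamma)^4$ are at most $2^{-Cq^{5/4}}$. The other terms sum to $\exp(O(\gamma^{-5}))$. Together with (5), this proves (1). ∎

## 4. One round of sparsification

We now handle weights and unbounded degrees. The following proposition finds a subgraph $H$ that is nearly a tree. It also finds a linear map that turns bounds on the edges of $H$ into bounds on all other edges.

**Proposition 9.** Let $G$ be a connected multigraph with $m$ edges and length ratio at most $2^{\mathrm{polylog}}$. Let $\kappa$ be an integer with $2\le\kappa\le$ polylog. In $O(m\log\kappa)$ expected work and polylog depth one can compute

- a connected spanning subgraph $H$,
- numbers $D_e\ge0$ for $e\in E(G)$, and
- a nonnegative linear map $\Theta:\mathbb R^{E(H)}\to\mathbb R^{E(G)\setminus E(H)}$, which can be applied within the same bounds,

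such that:

1. $\mathbb E\big[|E(H)|-|V(G)|+1\big]=O(m/\kappa)$.
2. $\mathbb ED_e=O(\kappa^{0.01})\,\ell_e$ for every $e$, and $(\Theta\ell)_e\le26D_e$ for $e\notin H$.
3. Let $v\ge0$ be any edge lengths on $H$. Suppose that $(f(x)-f(y))^2\le\operatorname{dist}_{H,v}(x,y)$ for all $x,y$. Then for all $e\notin H$ and $\gamma\in(0,1]$,
$$(\nabla_ef)^2\le C_\gamma\,(\Theta v)_e^{1-\gamma}\big(D_e\,\mathcal E_H(f)\big)^\gamma. \tag{8}$$
Here $\mathcal E_H$ uses the original lengths $\ell$.

*Proof.* **Step 1: a shallow forest with few roots.** Scale the lengths so that the smallest is one. Put $\beta=\kappa^{-1/400}/4$ and $p=\kappa^{-3}$. Let $r$ be as in Lemma 4, and let $\Gamma=4r+1=O(\kappa^{1/400}\log\kappa)$.

We grow a forest $F$ whose trees are either *free* or *grounded*. Each grounded tree has a fixed root. Initially every vertex is a free tree. At the start of phase $i=0,1,\dots$ we maintain two invariants:

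- every free tree has diameter at most $\Gamma^i$;
- every vertex of a grounded tree is within distance $\Gamma^i$ of its root.

In phase $i$, the edges with $\Gamma^{i-1}<\ell_e\le\Gamma^i$ become *active*. Form the multigraph of active edges. It has one node for each free tree that meets an active edge, and a single *ground* node representing all grounded trees.

Apply Lemma 4 to this multigraph, with the ground node forced to be marked, and add the cluster trees to $F$. The ground cluster attaches free trees to existing grounded trees, and never joins two grounded trees. Every other cluster becomes one tree. If such a cluster is marked, or contains more than $\kappa^3$ vertices of $G$, ground its tree at an arbitrary root. The invariants persist because $\Gamma=4r+1$.

An active edge is now *settled* if its endpoints lie in one free tree or are both grounded. It then receives the *scale* $D_e=3\Gamma^{i+1}$ and stops being active. An edge that is unsettled after $400$ active phases also stops being active; it is put into $H$, with $D_e=0$.

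By Lemma 4, an active edge survives a phase with probability at most $4\beta$, whatever the past. So at most $m/\kappa$ edges are put into $H$ in expectation. Also,
$$\mathbb ED_e\le\sum_{j=1}^{400}(4\beta)^{j-1}\,3\Gamma^{j+1}\ell_e=O(\kappa^{1/200}\log^{401}\kappa)\,\ell_e=O(\kappa^{0.01})\,\ell_e .$$
At most $800m$ free nodes occur over all phases, and the size rule creates at most $|V(G)|/\kappa^3$ roots. So the expected number of roots is $O(m/\kappa^3)$.

We store the free trees by union by size. When trees become grounded, we only flag their representatives. Free trees have at most $\kappa^3$ vertices, so locating an endpoint costs $O(\log\kappa)$. There are polylog many phases.

**Step 2: joining the roots.** For each edge $e$ that was settled with both endpoints grounded, join the two corresponding roots by an edge of length $D_e$. Let $M$ be a minimum spanning forest of this multigraph. Add the corresponding original edges to $F$, obtaining a forest $F^*$, and put $F^*$ into $H$. Distances between roots in $F^*$ are at most their distances in $M$.

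For a scale $D$, let $M_D$ consist of the edges of $M$ of length at most $D$. Let $Y_D$ be their total length divided by $D$. The scales form a geometric progression, so
$$\sum_DY_D\le2|E(M)|,\qquad\text{and hence}\qquad\mathbb E\sum_DY_D=O(m/\kappa^3). \tag{9}$$

Call a settled edge $e=xy$ *short* if $\operatorname{dist}_{F^*}(x,y)\le3D_e$, and *long* otherwise. For a short edge, let $(\Theta v)_e$ be the $v$-length of its path in $F^*$. Then $(\nabla_ef)^2$ is at most both $(\Theta v)_e$ and $3D_e\mathcal E_H(f)$, which gives (8).

*Claim.* If there is a long edge of scale $D$, then $Y_D\ge2$. Moreover, the endpoints of all such edges lie in at most $3Y_D$ vertex-disjoint subtrees of $F^*$, each of diameter at most $4D$.

A long edge was settled with both endpoints grounded, each within $D/3$ of its root. By the cycle property of minimum spanning forests, its two roots lie in one component of $M_D$. Since the edge is long, this component has total length $\lambda>2D$.

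Walk along an Euler tour of each such component. Choose the starting vertex as a center, and choose a new center whenever the distance walked since the last one exceeds $D$. This yields at most $1+2\lambda/D\le3\lambda/D$ centers per component. Every endpoint in question is within $F^*$-distance $2D$ of a center. The Voronoi cells of the centers in $F^*$, with ties broken by a fixed order and truncated at radius $2D$, prove the claim.

**Step 3: the long edges.** Let $\Delta$ be the constant of Proposition 7, and put $d=\kappa\Delta$. For each scale $D$, repeat the following $\lceil\log_2\kappa\rceil$ times on the remaining long edges of that scale. Let $\mu$ be their current number.

1. List their $2\mu$ endpoints as items, in preorder of $F^*$, and split the list into blocks of $d$ items. A block is *bad* if it is incomplete or has radius greater than $4D$. Move every edge with an item in a bad block into $H$.
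2. The other edges form a multigraph of maximum degree at most $d$ on the $N\le2\mu/d$ good blocks. Sample $S$ from it by Lemma 5, and move the edges of $S$ into $H$.
3. Apply Proposition 7 to $S$. Remove, as *resolved*, every edge whose two blocks lie in the same part.

After the last repetition, move all remaining edges into $H$.

In one repetition, the expected number of edges that remain is at most
$$\frac d\Delta\Big(\frac{\Delta N}8+3N\sqrt\Delta\Big)\le\frac{dN}4\le\frac\mu2 .$$
So the final leftovers number at most $m/\kappa$ in expectation. Each sample has at most $N\Delta/2\le\mu/\kappa$ edges, for an expected total of at most $2m/\kappa$. By the claim and Lemma 6(b), a repetition has at most $7Y_D$ bad blocks. By (9), bad blocks contribute $O(d\log\kappa\cdot m/\kappa^3)=O(m/\kappa)$ edges in expectation. This proves item 1.

To build the lists, write all endpoints in preorder once and sort them stably by scale. Each repetition then takes $O(\mu)$ expected work.

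**The map $\Theta$ on resolved edges.** Fix a repetition. For an item $x$ in a good block, let $t(x)$ be the $v$-length of the $F^*$-path to its leader. For an edge $e'=x'y'$ of $S$, put $z_{e'}=t(x')+v_{e'}+t(y')$. For a resolved edge $e=xy$ with blocks $a,b$, put
$$(\Theta v)_e=t(x)+t(y)+(\Phi z)_a+(\Phi z)_b .$$
For $v=\ell$ we have $t\le4D$ and $z\le9D$, so $(\Theta\ell)_e\le26D$. This completes item 2.

Let $f$ be as in item 3, and let $f'$ assign to each good block the value of $f$ at its leader. By hypothesis, $(\nabla_{e'}f')^2\le z_{e'}$ on $S$. The edges of $S$ belong to $H$ and have length at most $D$. So Lemma 6(a) bounds the unit-length energy of $f'$:
$$\mathcal E_S(f')\le3\sum_{e'\in S}(\nabla_{e'}f)^2+3\Delta\sum\operatorname{osc}^2=O(D)\,\mathcal E_H(f).$$
Inequality (1) now bounds $(f'(a)-f'(b))^2$ by the right side of (8). In addition,
$$(f(x)-f'(a))^2\le\min\{t(x),\,4D\,\mathcal E_H(f)\},$$
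and likewise for $y$. The triangle inequality gives (8).

Finally, apply (8) to the indicator function of a component of $H$. It shows that no edge of $G$ leaves that component, so $H$ is connected. ∎

## 5. Proof of Theorem 2

Let $k_1$ be a large integer constant, and put
$$k_{i+1}=k_i^2,\qquad\gamma_i=\frac1{20i^2},\qquad\alpha_i=0.9\prod_{j\ge i}(1-\gamma_j).$$
Then $3/4\le\alpha_i\le0.9$ and $\alpha_i=(1-\gamma_i)\alpha_{i+1}$. Since $C_{\gamma_i}=\exp(O(i^{10}))$, we may choose $k_1$ so that $C_{\gamma_i}\le k_i^{0.01}$ for all $i$.

We define a procedure $\mathrm{Build}(G,i,\bar\eta)$. It returns $T$ and $\lambda$ as in the theorem, together with numbers $u_e\ge\ell_e$ for all edges, such that
$$R_{G_\eta}(e)\le u_e\,\eta^{-\alpha_i}\quad\text{for all $e$ and all }\eta\in[1,\bar\eta], \tag{10}$$
$$\mathbb Eu_e\le k_i^{0.05}\ell_e,\qquad\mathbb E\sum_{e\notin T}\frac{u_e}{\lambda_e}\le k_i^{0.05}\,|E(G)|. \tag{11}$$

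If $\bar\eta\le1$ or $G$ has no edges, take any spanning tree, set $\lambda_e=\ell_e$ off the tree, and set $u_e=2\ell_e$. Otherwise write $k=k_i$ and $\alpha'=\alpha_{i+1}$, and proceed as follows.

1. Apply Proposition 9 with $\kappa=k^2$, obtaining $H$, $D$ and $\Theta$.
2. Take a spanning tree of $H$ and compress it onto the endpoints of the other edges of $H$. Add those other edges back, and call the result $G'$. If $H$ is a tree, let $G'$ be a single vertex.
3. Call $\mathrm{Build}(G',i+1,\bar\eta/k)$, obtaining $T',\lambda',u'$.
4. Each edge $g$ of $G'$ stands for a path $P_g$ in $H$ of the same length $\ell'_g$. For each $g\notin T'$, *drop* one edge $e\in P_g$, chosen with probability $\ell_e/\ell'_g$, and set
$$\lambda_e=\min(\ell_e,\lambda'_g/k),\qquad v_e=2\ell'_g+k^{-0.1}u'_g .$$
5. The undropped edges of $H$ form a spanning tree $T$. For them, set $\lambda_e=0$ and $v_e=\ell_e$.
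6. For $e\in H$, set $u_e=v_e$. For $e\notin H$, set
$$\lambda_e=\ell_e,\qquad u_e=\ell_e+2C_{\gamma_i}\big((\Theta v)_e+D_e\big).$$

The paths $P_g$ are internally disjoint, and $\mathbb E|E(G')|=O(|E(G)|/k^2)$.

**Proof of (10).** Fix $\eta\in[1,\bar\eta]$. Let $H_\eta$ be $H$ with the lengths of $G_\eta$. We first show that
$$R_{H_\eta}(e)\le v_e\,\eta^{-\alpha'}\quad\text{for all }e\in H. \tag{12}$$
For $e\in T$ this is clear, since $e$ has length $\ell_e/\eta$.

Now let $e$ be dropped from $P_g$. If $\eta<k$, then $e$ has length at most $\ell'_g/\eta+\ell'_g/k\le2\ell'_g/\eta$, which suffices. Suppose that $\eta\ge k$. For every edge $h$ of $G'$, the path $P_h$ has length at most
$$\frac{\ell'_h}\eta+\frac{\lambda'_h}k=\frac1k\Big(\frac{\ell'_h}{\eta/k}+\lambda'_h\Big)$$
in $H_\eta$. So the resistance between the ends of $P_g$ is at most
$$k^{-1}R_{G'_{\eta/k}}(g)\le k^{\alpha'-1}u'_g\,\eta^{-\alpha'}\le k^{-0.1}u'_g\,\eta^{-\alpha'}.$$
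The edges of $P_g$ other than $e$ have total length at most $\ell'_g/\eta$. The triangle inequality proves (12), and hence (10) for $e\in H$.

Next let $e\notin H$, and let $f$ satisfy $\mathcal E_{G_\eta}(f)\le1$. Lengths in $G_\eta$ are at most $2\ell$, so $\mathcal E_H(f)\le2$. By (12) and the triangle inequality for resistance,
$$(f(x)-f(y))^2\le\eta^{-\alpha'}\operatorname{dist}_{H,v}(x,y)\quad\text{for all }x,y .$$
Apply (8) with the lengths $\eta^{-\alpha'}v$:
$$(\nabla_ef)^2\le C_{\gamma_i}\big(\eta^{-\alpha'}(\Theta v)_e\big)^{1-\gamma_i}(2D_e)^{\gamma_i}\le u_e\,\eta^{-\alpha_i}.$$
This proves (10).

**Proof of (11).** Condition on steps 1 and 2. By induction, $\mathbb Eu'_g\le k^{0.1}\ell'_g$. The choice in step 4 therefore gives $\mathbb Ev_e\le4\ell_e$ for every $e\in H$. The map $\Theta$ is now fixed, linear and nonnegative, so $\mathbb E(\Theta v)_e\le104D_e$. Removing the conditioning,
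$$\mathbb Eu_e=O(C_{\gamma_i}k^{0.02})\,\ell_e=O(k^{0.03})\,\ell_e .$$

In the sum in (11), the edges outside $H$ thus contribute $O(k^{0.03})|E(G)|$. An edge $e$ dropped from $P_g$ has $v_e\le3u'_g$, and so
$$\frac{u_e}{\lambda_e}\le\frac{v_e}{\ell_e}+\frac{3k\,u'_g}{\lambda'_g}.$$
By induction, the dropped edges contribute at most
$$4|E(G)|+3k^{1.1}\,\mathbb E|E(G')|=O(|E(G)|).$$
All implied constants are absolute, so (11) holds if $k_1$ is large enough.

**Cost.** Round $i$ is executed only if $k_1\cdots k_{i-1}$ is less than the original $\bar\eta$. Since $k_i=k_1\cdot(k_1\cdots k_{i-1})$, every $\kappa$ that we use is polylog. Every edge in every round stands for a path of the input graph, so length ratios are at most $nW$. Hence Proposition 9 always applies.

If round $i$ has $m_i$ edges, it costs $O(m_i\log k_i)$, and $\mathbb Em_{i+1}=O(\mathbb Em_i/k_i^2)$. The total expected work is $O(m)$.

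Finally, run $\mathrm{Build}(G,1,\bar\eta)$ and set $a_e=\lceil u_e/\lambda_e\rceil$. Repeat until $\sum a_e\le2(k_1^{0.05}+1)m$. By Markov's inequality, this takes at most two attempts in expectation. Since $\alpha_1\ge3/4$, Theorem 2 follows from (10). ∎

## 6. The solver

We may assume that $n$ exceeds a large constant and that $G$ is not a tree. Right-hand sides are orthogonal to $\mathbf 1$, and potentials are taken modulo constants.

For a constant $\rho$, put
$$\varepsilon_0=\frac1{48\rho},\qquad\varepsilon_1=\frac{\varepsilon_0}{8\rho},\qquad\nu=\big\lceil2\sqrt\rho\,\ln(16\sqrt\rho/\varepsilon_0)\big\rceil .$$
Fix $\rho$ so large that $\nu\le\rho^{3/4}/2$. Let $J=O(\log\log n)$ be the least integer with $2^J\ge\log^5n\cdot\log(nW)$.

Apply Theorem 2 with $\bar\eta=\rho^J$, and let $A_j$ be the Laplacian of $G_{\rho^j}$. Then
$$\tfrac12L\preceq A_0\preceq L,\qquad A_j\preceq A_{j+1}\preceq\rho A_j .$$
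Write $A_j=\rho^jL_T+\sum_{e\notin T}w_e^{(j)}\chi_e\chi_e^\top$, where $\chi_e$ is the signed incidence vector of $e$.

Let $a=\sum a_e$. Draw edges $e_1,\dots,e_c$ independently, choosing $e$ with probability $a_e/a$. With a table that lists each edge $a_e$ times, a draw takes constant work. We call
$$M=\rho^jL_T+\frac1c\sum_{i=1}^c\frac a{a_{e_i}}\,w^{(j)}_{e_i}\chi_{e_i}\chi_{e_i}^\top$$
a *$c$-sample* of $A_j$. It satisfies $\mathbb EM=A_j$. For fixed $x$, independence and Theorem 2 give
$$\mathbb E\|(M-A_j)x\|_{A_j^+}^2\le\frac ac\sum_{e\notin T}\frac{w_e^{(j)}\chi_e^\top A_j^+\chi_e}{a_e}\,w_e^{(j)}(\chi_e^\top x)^2\le\frac{a\rho^{-3j/4}}c\,\|x\|_{A_j}^2. \tag{13}$$

We construct procedures $\mathrm{Solve}_j$, aiming at the guarantee
$$\mathbb E\|\mathrm{Solve}_j(b)-A_j^+b\|_{A_j}^2\le\varepsilon_0^2\|A_j^+b\|_{A_j}^2\quad\text{for every }b. \tag{14}$$
We first describe them on full vectors. Section 6.3 implements them with the required work.

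### 6.1 The recursion

For $j<J$, let $c_j=\lceil\varepsilon_1^{-2}a\rho^{-3j/4}\rceil$ and $\mu=1-\rho^{-1/2}$. The procedure $\mathrm{Solve}_j(b)$ runs Polyak's heavy-ball iteration [Pol64]. Starting from $x_{-1}=x_0=0$, it computes
$$x_{t+1}=x_t+\mu^2(x_t-x_{t-1})+\mathrm{Solve}_{j+1}(b-M_tx_t)$$
and returns $x_\nu$. Each $M_t$ is a fresh $c_j$-sample of $A_j$, and each recursive call uses fresh randomness.

**Lemma 10.** If (14) holds for $j+1$, then it holds for $j$.

*Proof.* Write $A=A_j$, $B=A_{j+1}$ and $K=B^+A$. On $\mathbf 1^\perp$, the operator $K$ is self-adjoint for the $A$-inner product, with spectrum in $[1/\rho,1]$. For a random vector $y$, let $[y]=(\mathbb E\|y\|_A^2)^{1/2}$; this is a norm. Normalize so that $\|A^+b\|_A=1$.

The errors $e_t=x_t-A^+b$ satisfy
$$e_{t+1}=(1+\mu^2-K)e_t-\mu^2e_{t-1}+\xi_t,$$
where $\xi_t=\mathrm{Solve}_{j+1}(b-M_tx_t)-B^+(b-Ax_t)$. Using $A\preceq B$, the guarantee for $j+1$, and (13), we get
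$$[\xi_t]\le\varepsilon_0\big([e_t]+\varepsilon_1[x_t]\big)+\varepsilon_1[x_t]\le3\varepsilon_0[e_t]+2\varepsilon_1 .$$

Define polynomials by $p_{-1}=0$, $p_0=1$ and $p_{t+1}(\lambda)=(1+\mu^2-\lambda)p_t(\lambda)-\mu^2p_{t-1}(\lambda)$. For $\lambda\in[1/\rho,1]$ we have $|1+\mu^2-\lambda|\le2\mu$. So both characteristic roots have modulus $\mu$, and $|p_t(\lambda)|\le(t+1)\mu^t$. Solving the recurrence gives
$$e_t=\big(p_t(K)-\mu^2p_{t-1}(K)\big)e_0+\sum_{i<t}p_i(K)\,\xi_{t-1-i}.$$
Therefore
$$[e_t]\le2(t+1)\mu^t+\sum_{i<t}(i+1)\mu^i\big(3\varepsilon_0[e_{t-1-i}]+2\varepsilon_1\big).$$

Let $s=1-1/(2\sqrt\rho)$. Then
$$\mu\le s^2,\qquad(t+1)s^t\le2\sqrt\rho,\qquad\sum_i(i+1)s^i=4\rho,\qquad\sum_i(i+1)\mu^i=\rho .$$
We claim that $[e_t]\le8\sqrt\rho\,s^t+4\rho\varepsilon_1$. Assuming this for all earlier times, we obtain
$$[e_t]\le4\sqrt\rho\,s^t+96\varepsilon_0\rho^{3/2}s^{t-1}+\rho\varepsilon_1(12\varepsilon_0\rho+2)\le8\sqrt\rho\,s^t+4\rho\varepsilon_1,$$
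which proves the claim. At $t=\nu$, each of the two terms is at most $\varepsilon_0/2$. ∎

### 6.2 The last level

At level $J$ the instances are small enough for an existing solver.

**Fact** ([SZ23, Theorem 1.1]). Consider a Laplacian system with $n'$ vertices and $m'$ nonzeros. With high probability it can be solved to relative error $\varepsilon'$ in the Laplacian norm, using $O(m'\log^3n'\log\log n'\log(1/\varepsilon'))$ work and $O(\log^2n'\log\log n'\log(1/\varepsilon'))$ depth.

That algorithm builds a random preconditioner without looking at the right-hand side, and then runs Richardson iteration. So, for fixed randomness, its output is linear in the right-hand side. If it exceeds its resource bounds, we stop it and return zero.

Let $\eta=\rho^J$. The procedure $\mathrm{Solve}_J(b)$ draws a $c_J$-sample $M=\eta L_T+L_X$ of $A_J$. Here $c_J=\lceil C\varepsilon_0^{-2}a\eta^{-3/4}\ln n\rceil$ for a large constant $C$.

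By Theorem 2, each sampled term is at most $(a\eta^{-3/4}/c_J)A_J$ in the semidefinite order. The deterministic term can be split into pieces that are equally small. So the matrix Chernoff bound [Tro12] gives, with probability at least $1-1/n$,
$$(1-\varepsilon_0/4)A_J\preceq M\preceq(1+\varepsilon_0/4)A_J .$$
In that case $M^+b$ approximates $A_J^+b$ with relative error at most $\varepsilon_0/3$.

Write $M^+b=x^\circ+x'$, where $x^\circ=L_T^+b/\eta$ and $Mx'=-L_Xx^\circ$. Let $U$ consist of the endpoints of the sampled edges and $\lceil\sqrt n\rceil$ arbitrary vertices. The vector $L_Xx^\circ$ is supported on $U$. So $x'$ is found by solving a system in $\eta L_{T|U}+L_X$ and extending the solution harmonically along $T$. The harmonic extension of a vector $y$ is $L_T^+L_{T|U}\,y$, and extension preserves energy.

We solve the compressed system using the Fact. We have $\eta L_T\preceq M\preceq2\eta L\preceq2mnW\,\eta L_T$, and hence $\|x'\|_M\le(nW)^{O(1)}\|M^+b\|_M$. So accuracy $\varepsilon'=(nW)^{-O(1)}$ makes the total relative error at most $\varepsilon_0$. Since $|U|\ge\sqrt n$, the failure probability is $n^{-\Omega(1)}$.

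For the analysis, define an *ideal* $\mathrm{Solve}_J$ that replaces any output of relative error greater than $\varepsilon_0$ by the exact answer. It satisfies (14). By Lemma 10, so does the resulting ideal $\mathrm{Solve}_0$. There are only $\nu^J=$ polylog calls at level $J$. So the real and ideal runs of $\mathrm{Solve}_0$ agree with probability $1-o(1)$.

### 6.3 Implementation in linear work

The sampling distribution does not depend on the iterates. We therefore draw all samples for one run of $\mathrm{Solve}_0$ in advance. The *terminals* of a call are the endpoints of all edges sampled by that call or its descendants, together with the extra vertices of Section 6.2.

A call with terminal set $U$ and right-hand side $b$ never sees $b$ in full. It has the following interface.

- **Input:** the tree $T|U$, the samples of the call and its descendants with pointers into this tree, and the values of $L_T^+b$ on $U$.
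- **Output:** a scalar $\sigma$ and a vector $z\perp\mathbf 1$ supported on $V(T|U)$. They represent the vector $L_T^+(\sigma b+z)$.

The last level has this form by Section 6.2.

At a level $j<J$, store each iterate as $x_t=L_T^+(\sigma_tb+z_t)$. Its values on $U$ come from the input and one solve in $T|U$. Writing $M_t=\rho^jL_T+L_{X_t}$, the next right-hand side is
$$b'=b-M_tx_t=(1-\rho^j\sigma_t)\,b-\big(\rho^jz_t+L_{X_t}x_t\big).$$
This is a multiple of $b$ plus a known vector supported on $V(T|U)$. One more solve in $T|U$ therefore gives $L_T^+b'$ on $U$.

Let $U'\subseteq U$ be the terminals of the child call. Compress $T|U$ to $T|U'$ and call the child. It returns a representation of $L_T^+(\sigma'b'+z')$. Since $V(T|U')\subseteq V(T|U)$, substituting for $b'$ puts this vector in the parent's format.

Let $m_j$ be the number of terminals of a level-$j$ call, counted with multiplicity. Apart from its children, a call at level $j<J$ takes $O(m_j)$ work, because $\nu$ is constant. There are $\nu^j$ such calls. Since $\nu\rho^{-3/4}\le1/2$ and $a=O(m)$,
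$$\nu^jm_j=O\Big(\sum_{i=j}^{J-1}\nu^{i+1}c_i+\nu^J(c_J+\sqrt n)\Big)=O\big(m2^{-j}+m2^{-J}\log n\big)+\sqrt n\cdot\text{polylog}.$$
The sum over $j<J$ is $O(m)$. The calls at level $J$ cost
$$\big(m2^{-J}\log n+\sqrt n\cdot\text{polylog}\big)\cdot O\big(\log^4n\,\log(nW)\big)=O(m).$$
At the top, two solves in $T$ convert to and from full vectors. There are polylog many calls in all, each of polylog depth. So $\mathrm{Solve}_0$ takes $O(m)$ expected work and polylog expected depth.

### 6.4 Proof of Theorem 1

Start from $x=0$. In each round compute
$$x'=x+\tfrac23\,\mathrm{Solve}_0(b-Lx).$$
Replace $x$ by $x'$ if this lowers $x^\top Lx-2b^\top x$. That quantity differs from $\|x-L^+b\|_L^2$ by a constant, so the error never increases.

The spectrum of $A_0^+L$ on $\mathbf 1^\perp$ lies in $[1,2]$. An exact solve in $A_0$ would thus multiply the error by at most $1/3$. With the ideal solver, the root-mean-square factor is at most $1/3+2\varepsilon_0\le1/2$. The real solver differs from the ideal one with probability at most $1/4$.

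Each round therefore multiplies the expected squared error by at most $1/4+1/4=1/2$. So $\lceil2\log_2(1/\varepsilon)\rceil$ rounds suffice. ∎

## 7. Proof of Corollary 3

Fix the randomness of one run of $\mathrm{Solve}_0$, preceded by projection onto $\mathbf 1^\perp$. The run is then a linear circuit, of expected size $O(m)$ and polylog depth, that computes some matrix $Z$. Reversing the circuit applies $Z^\top$ within the same bounds.

Let $g_e$ be independent standard Gaussians, and compute
$$\phi=Z^\top\sum_eg_e\sqrt{w_e}\,\chi_e .$$
Given $Z$, the number $\chi_e^\top\phi$ is a centered Gaussian of variance $\|Z\chi_e\|_L^2$.

Apply (14) and Markov's inequality to the ideal run. With probability at least $0.99-o(1)$, this variance is within a constant factor of $R_G(e)$. Hence $(\chi_e^\top\phi)^2$ is within a constant factor of $R_G(e)$ with probability at least $0.9$. The median over $O(\log n)$ independent runs is correct for all edges with high probability.

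Sampling edges according to these estimates, as in [SS11], gives the sparsifier. ∎

## References

- [AALO18] V. L. Alev, N. Anari, L. C. Lau, S. Oveis Gharan. Graph clustering using effective resistance. ITCS 2018.
- [AKPW95] N. Alon, R. Karp, D. Peleg, D. West. A graph-theoretic game and its application to the k-server problem. SIAM J. Comput., 1995.
- [BDKY15] I. Benjamini, H. Duminil-Copin, G. Kozma, A. Yadin. Disorder, entropy and harmonic functions. Ann. Probab., 2015.
- [BST19] N. Bansal, O. Svensson, L. Trevisan. New notions and constructions of sparsification for graphs and hypergraphs. FOCS 2019.
- [BZ26] Y. Baumann, G. Zöcklein. Parallel spectral graph sparsification via low diameter decompositions. arXiv:2607.25059.
- [CKM+14] M. Cohen, R. Kyng, G. Miller, J. Pachocki, R. Peng, A. Rao, S. C. Xu. Solving SDD linear systems in nearly $m\log^{1/2}n$ time. STOC 2014.
- [CKT96] R. Cole, P. Klein, R. Tarjan. Finding minimum spanning forests in logarithmic time and linear work using random sampling. SPAA 1996.
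- [FGV21] S. Forster, M. Grösbacher, T. de Vos. An improved random shift algorithm for spanners and low diameter decompositions. OPODIS 2021.
- [GSSB15] Y. Gu, J. Shun, Y. Sun, G. Blelloch. A top-down parallel semisort. SPAA 2015.
- [Hed72] L. I. Hedberg. On certain convolution inequalities. Proc. AMS, 1972.
- [JáJ92] J. JáJá. *An Introduction to Parallel Algorithms.* Addison-Wesley, 1992.
- [JS21] A. Jambulapati, A. Sidford. Ultrasparse ultrasparsifiers and faster Laplacian system solvers. SODA 2021; arXiv:2011.08806.
- [KLP12] I. Koutis, A. Levin, R. Peng. Improved spectral sparsification and numerical algorithms for SDD matrices. STACS 2012.
- [KM07] I. Koutis, G. Miller. A linear work, $O(n^{1/6})$ time, parallel algorithm for solving planar Laplacians. SODA 2007.
- [KMP11] I. Koutis, G. Miller, R. Peng. A nearly-$m\log n$ time solver for SDD linear systems. FOCS 2011.
- [LPS15] Y. T. Lee, R. Peng, D. Spielman. Sparsified Cholesky solvers for SDD linear systems. arXiv:1506.08204.
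- [Mad10] A. Mądry. Fast approximation algorithms for cut-based problems in undirected graphs. FOCS 2010.
- [MPX13] G. Miller, R. Peng, S. C. Xu. Parallel graph decompositions using random shifts. SPAA 2013.
- [Pol64] B. Polyak. Some methods of speeding up the convergence of iteration methods. USSR Comput. Math. Math. Phys., 1964.
- [PS14] R. Peng, D. Spielman. An efficient parallel solver for SDD linear systems. STOC 2014.
- [PSZZ26] R. Peng, S. Sachdeva, P. Zhang, Y. Zhao. Nested effective resistance partitions and Eulerian sparsification. arXiv:2612.03239.
- [SS11] D. Spielman, N. Srivastava. Graph sparsification by effective resistances. SIAM J. Comput., 2011.
- [ST04] D. Spielman, S.-H. Teng. Nearly-linear time algorithms for graph partitioning, graph sparsification, and solving linear systems. STOC 2004.
- [SV88] B. Schieber, U. Vishkin. On finding lowest common ancestors: simplification and parallelization. SIAM J. Comput., 1988.
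- [SZ23] S. Sachdeva, Y. Zhao. A simple and efficient parallel Laplacian solver. SPAA 2023; arXiv:2304.14345.
- [Tro12] J. Tropp. User-friendly tail bounds for sums of random matrices. Found. Comput. Math., 2012.
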